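\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\ad}{\operatorname{ad}}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\b{\mathfrak b}
\def\k{\mathbf k}
\def\F{\mathbb F}

\title{WEIERSTRASS SECTIONS AND THE POLYNOMIAL CONJECTURE OF CORWIN AND GREENLEAF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The centre of the algebra of invariant differential operators on a homogeneous line bundle over a nilpotent homogeneous space is shown to be canonically isomorphic to the centre of the corresponding Poisson algebra. This proves Duflo's conjecture for all nilpotent Lie algebras and, in particular, the polynomial conjecture of Corwin and Greenleaf. Both algebras are reduced by a succession of Weierstrass sections over fields of parameters. The resulting denominators are controlled by reduction modulo large primes.
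\end{abstract}

\section{Introduction.}

In what follows $\k$ is a field of characteristic zero, $\g$ a finite dimensional nilpotent Lie algebra over $\k$, $\h$ a subalgebra and $\lambda\in\h^*$ a linear form vanishing on $[\h,\h]$. Set $\h_\lambda=\{\eta-\lambda(\eta)\mid\eta\in\h\}$ and let $\Gamma$ be the linear subvariety of $\g^*$ formed by the extensions of $\lambda$.

\subsection{}\label{1.1}

The triple $(\g,\h,\lambda)$ gives rise to two algebras of invariants,
$$A=(U(\g)/U(\g)\h_\lambda)^{\h},\qquad P=(S(\g)/S(\g)\h_\lambda)^{\h}=\k[\Gamma]^{\h}.$$
The first is associative and the second is a Poisson algebra. Write $Z(A)$ for the centre of $A$ and $Z(P)$ for the Poisson centre of $P$.

When $\h=0$, a classical theorem of Dixmier \cite{Dix} states that symmetrization is an algebra isomorphism of $Z(P)$ onto $Z(A)$. In 1986 Duflo \cite{Du} asked whether these two centres are always isomorphic. His question, now known as Duflo's conjecture, concerns arbitrary Lie algebras. In general it involves a shift of $\lambda$ by a half-trace, which is zero in the nilpotent case.

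\subsection{}\label{1.2}

Let $G$ be a connected, simply connected, real nilpotent Lie group and $H$ a closed connected subgroup, with Lie algebras $\g_{\mathbb R}$ and $\h_{\mathbb R}$. Take $f\in\g_{\mathbb R}^*$ vanishing on $[\h_{\mathbb R},\h_{\mathbb R}]$. Let $\tau$ be the representation induced from the character $\exp\eta\mapsto e^{if(\eta)}$ of $H$, and set $\Gamma_\tau=f+\h_{\mathbb R}^\perp$. The algebra $D_\tau(G/H)$ of invariant differential operators on the associated line bundle is the algebra $A$ attached to the complexified Lie algebras and to $\lambda=-if|_\h$.

In 1992 Corwin and Greenleaf \cite{CG} proved that $D_\tau(G/H)$ is commutative when $\tau$ has finite multiplicities. They made two conjectures. The first was the converse, which was established by Fujiwara, Lion, Magneron and Mehdi \cite{FLMM}. The second is the \textit{polynomial conjecture}: if $\tau$ has finite multiplicities, then $D_\tau(G/H)$ is isomorphic to $\mathbb C[\Gamma_\tau]^H$.

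\subsection{}\label{1.3}

So far as we know, the polynomial conjecture has been obtained only under extra hypotheses. These include the existence of a suitable common polarization \cite{CG}, the cases treated by Fujiwara \cite{Fu1}, and the symmetric case, due to Benoist \cite{Be}. An account is given in \cite{BFL1}. For finite multiplicities in general, Fujiwara \cite{Fu2} attached to each operator an eigenvalue function, defined at the generic points of $\Gamma_\tau$. The difficulty is to show that this function has no poles and that every invariant polynomial occurs.

The analogous conjecture for \textit{restrictions} of irreducible representations was proved by Baklouti, Fujiwara and Ludwig \cite{BFL2}. Outside the nilpotent case, Duflo's conjecture has been studied notably by Rouvi\`ere \cite{Ro} and by Cattaneo and Torossian \cite{CT} for symmetric pairs, and by Knop \cite{Kn} for reductive groups.

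\subsection{}\label{1.4}

Our main result needs no hypothesis on $\h$, on $\lambda$ or on multiplicities.

\begin{thm}\label{main}
There is a canonical algebra isomorphism $\Phi:Z(A)\rightarrow Z(P)$, which preserves degrees and principal symbols. Moreover $A$ is commutative if and only if $P$ is Poisson commutative.
\end{thm}

The last sentence is an algebraic form of the criterion of \cite{FLMM} and comes out of the same proof. Combining the theorem with the commutativity theorem of \cite{CG} recalled in \ref{1.2}, we obtain the polynomial conjecture.

\begin{cor}\label{CGcor}
If $\tau$ has finite multiplicities, then $D_\tau(G/H)$ is isomorphic to $\mathbb C[\Gamma_\tau]^H$.
\end{cor}

In \ref{5.1} we show that $\Phi$ computes Fujiwara's eigenvalues. Thus the conjecture also holds in this more precise form.

\subsection{}\label{1.5}

The plan of the proof has a parallel in the study of Weierstrass sections by Fauquant-Millet and Joseph \cite{FJ}. A Weierstrass section is a linear subvariety whose regular functions are exactly the restrictions of the invariants, restriction being injective. A rational slice has this property only after one invariant $d$ has been inverted \cite[1.5]{FJ}. To get from a rational statement to a polynomial one, it remains to examine the zero divisor of $d$ \cite[Sect. 3]{FJ}.

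We treat $A$ and $P$ simultaneously. After certain invariants have been adjoined to the base field, a hyperplane becomes a Weierstrass section for a one-parameter subgroup. It reduces both algebras to those of a smaller problem. Repeating this identifies the two centres up to denominators. The individual steps go back to Kirillov and Dixmier, see \cite[Chap. 4]{Dix}. We carry them out for Lie--Rinehart algebras, so that the invariants which are adjoined need not be central.

\subsection{}\label{1.6}

In the situation of \cite{FJ}, an adapted pair supplies a grading with which to rule out denominators. A nilpotent Lie algebra has no non-zero semisimple inner derivation, so a substitute is needed. We show that $W\in Z(A)$ and $F=\Phi(W)$ satisfy
$$W^p=s(F)$$
modulo large primes $p$, where $s$ raises scalars and elements of $\g$ to their $p^{th}$ powers. This identity survives each reduction step, and it forces $W$ and $F$ to have the same poles (Proposition \ref{poles}).

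Comparing an algebra with its classical limit through its centre modulo $p$ is an idea used by Tsuchimoto \cite{Ts} and by Belov-Kanel and Kontsevich \cite{BK} for Weyl algebras. The argument of \ref{5.1} is a computation of a $p$-support in the sense of \cite{Ko}.

\section{Invariants over a field of parameters.}

\subsection{Definition.}\label{2.1}

Let $K$ be a field containing $\k$. By a Lie--Rinehart algebra over $K$ we mean a finite dimensional $K$-vector space $L$ with a $\k$-bilinear Lie bracket and a $K$-linear Lie homomorphism $L\rightarrow\operatorname{Der}_\k K$, such that
$$[\xi,a\xi']=a[\xi,\xi']+\xi(a)\xi',\qquad \xi,\xi'\in L,\ a\in K.$$
The kernel $\n$ of this homomorphism is called the kernel of $L$. It is an ideal of $L$ and a Lie algebra over $K$. For $e\in\n$, the map $\xi\mapsto[\xi,e]$ is $K$-linear.

\begin{defi}
A \textit{datum} is a quadruple $(K,L,z,\h)$, where $\h$ is a $K$-subalgebra of $\n$ and $z\in\n\setminus\h$, such that $\n$ has a basis $e_0=z,e_1,\ldots,e_m$ with
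$$[L,e_j]\subset\sum_{i<j}Ke_i\quad\text{for all }j.\eqno{(*)}$$
\end{defi}

In particular $\n$ is nilpotent and $[L,z]=0$. The triple of the Introduction gives the datum with $K=\k$, $L=\n=\g\oplus\k z$ and subalgebra $\{\eta-\lambda(\eta)z\mid\eta\in\h\}$.

Condition $(*)$ is inherited in the following sense. Let $\n_1$ be a subspace of $\n$ stable under a subspace $L_1$ of $L$. Choose one element in each non-empty set $\n_1\cap(e_j+\sum_{i<j}Ke_i)$. These elements form a basis of $\n_1$ satisfying $(*)$ with respect to $L_1$.

\subsection{}\label{2.2}

Let $U(L)$ be the enveloping algebra of $L$. It is generated by $K$ and $L$, and $\xi a-a\xi=\xi(a)$. Rinehart's form of the Poincar\'e--Birkhoff--Witt theorem \cite[Thm. 3.1]{Ri} states that its associated graded algebra is the symmetric algebra $S(L)$ over $K$. The latter is a Poisson algebra with $\{\xi,\xi'\}=[\xi,\xi']$ and $\{\xi,a\}=\xi(a)$. Given a datum, set
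$$M=U(L)/\big(U(L)\h+U(L)(z-1)\big),\qquad O=S(L)/(\h,z-1).$$
Now $\h$ acts on $M$ by left multiplication and on $O$ by the Poisson bracket. Set $A=M^\h$ and $P=O^\h$. Products and brackets of representatives make $A$ an associative algebra and $P$ a Poisson algebra. Both contain $K$. For the datum of a triple they are the algebras of \ref{1.1}.

The ordered monomials $\xi^\alpha$ in a basis of a complement to $\h+Kz$ in $L$ form a $K$-basis of both $M$ and $O$. Filtering by degree, each has associated graded space $S(L/(\h+Kz))$. The leading term of an element is called its \textit{symbol}.

If $L_0$ is a Lie--Rinehart subalgebra containing $\h+Kz$, the spaces $M(L_0)$, $O(L_0)$ attached to $(K,L_0,z,\h)$ embed in $M$, $O$. Given a basis $\xi_1,\ldots,\xi_r$ of a complement to $L_0$ in $L$, each element of $M$ is uniquely of the form
$$\sum_\alpha\xi^\alpha m_\alpha,\qquad m_\alpha\in M(L_0).\eqno{(*)}$$
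The same holds for $O$.

\subsection{}

\begin{lemma}\label{kernel}
One has $Z(A)\subset M(\n)$ and $Z(P)\subset O(\n)$.
\end{lemma}

\begin{proof}
The linear forms $\xi\mapsto\xi(a)$, $a\in K$, span the dual of $L/\n$. Hence there are $a_1,\ldots,a_r\in K$ and a basis $\xi_1,\ldots,\xi_r$ of a complement to $\n$ with $\xi_i(a_j)=\delta_{ij}$. Write $W\in Z(A)$ as in \ref{2.2}$(*)$, with $L_0=\n$. Since $K$ commutes with $\n$,
$$0=Wa_j-a_jW=\sum_\alpha\alpha_j\,\xi^{\alpha-\varepsilon_j}m_\alpha,$$
where $\varepsilon_j$ is the $j^{th}$ unit vector. Thus $m_\alpha=0$ for $\alpha\neq0$. For $F\in Z(P)$, apply the same computation to $\{F,a_j\}$.
\end{proof}

\section{Frobenius pairs.}\label{3}

In this section the datum satisfies $L=\n$, so $L$ is an ordinary nilpotent Lie algebra over $K$.

\subsection{}\label{3.1}

Choose a basis of $\n$ made up of $z$, a basis of $\h$ and a basis of a complement. Let $R$ be a finitely generated subring of $K$ containing $1/(\dim\n)!$, the structure constants, and the coefficients of the finitely many elements under discussion. A \textit{reduction} is a homomorphism from $R$ to a field $\F$ of characteristic $p>0$. It gives $\n_\F$, $M_\F$ and $O_\F$, with the same monomial bases. We keep the same notation for an element and its reduction.

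An assertion is said to hold for \textit{almost all reductions} if, for some such $R$, it holds for all of them. We may always enlarge $R$, so this does not depend on the chosen basis. A non-zero element $a$ of $R$ remains non-zero in some reduction, because $R[a^{-1}]$ has a finite residue field. Hence an equality in $K$ which holds for almost all reductions is true.

Since $p>\dim\n$, all brackets of length $\geq p$ vanish in $\n_\F$. Thus $\xi^p$ is central in $U(\n_\F)$ for every $\xi\in\n_\F$. By Jacobson's formula \cite[V.7]{Ja}, the difference $(\xi+\xi')^p-\xi^p-\xi'^p$ is a linear combination of brackets of length $p$, so it is zero. We therefore have a ring homomorphism
$$s:S(\n_\F)\longrightarrow Z(U(\n_\F)),\qquad s(a)=a^p\ \ (a\in\F),\quad s(\xi)=\xi^p\ \ (\xi\in\n_\F).$$
It is compatible with homomorphisms of such Lie algebras. It sends $z-1$ to $(z-1)^p$ and $\eta\in\h_\F$ to $\eta^p$. Hence it induces a map $s:O_\F\rightarrow M_\F$, given in the monomial bases by
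$$s\Big(\sum f_\alpha\xi^\alpha\Big)=\sum f_\alpha^p\,\xi^{p\alpha}.\eqno{(*)}$$

\begin{defi}
A pair $(W,F)\in A\times P$ is called a \textit{Frobenius pair} if $W^p=s(F)$ for almost all reductions.
\end{defi}

Since $W$ is $\h$-invariant, $W^p$ is the class of $u^p$ for any representative $u$ of $W$.

\subsection{}

\begin{lemma}\label{symbol}
\

(i) Over a field of any characteristic, let $u=\sum w_\alpha\xi^\alpha$ be a non-zero combination of the ordered monomials of \ref{2.2}, with leading term $\sigma$. Then the class of $u^r$ in $M$ has symbol $\sigma^r$. In particular it is non-zero.

(ii) In a Frobenius pair $(W,F)$ the two members have the same symbol, and $W$ determines $F$.
\end{lemma}

\begin{proof}
As a module over $S(\n)$, the graded space of $M$ is the quotient ring $S(\n/(\h+Kz))$, which is a domain. This gives $(i)$. By $(i)$ and \ref{3.1}$(*)$, the symbols of $W$ and $F$ have the same $p^{th}$ power for almost all reductions, so they are equal. Finally $s$ is injective by \ref{3.1}$(*)$.
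\end{proof}

\subsection{Denominators.}\label{3.3}

Let $y$ be a central element of $\n$ not lying in $\h+Kz$, and let $t$ be an indeterminate. Set
$$K'=K(t),\qquad \n'=(K'\otimes_K\n)/K'(y-tz).$$
With the images of $z$ and $K'\otimes\h$, this is a datum over $K'$. Denote its spaces by $M'$ and $O'$.

Choose a basis $y,\xi_1,\ldots,\xi_n$ of a complement to $\h+Kz$ in $\n$. The monomials $\xi^\alpha$ form a $K'$-basis of $M'$ and of $O'$. Since $y$ becomes $t$, the spaces $M$ and $O$ identify with their $K[t]$-spans.

\begin{prop}\label{poles}
Let $(W,F)$ be a Frobenius pair for $\n'$. Then $W\in M$ if and only if $F\in O$. When this holds, $(W,F)$ is a Frobenius pair for $\n$.
\end{prop}

\begin{proof}
Write $W=\sum w_\alpha\xi^\alpha$ and $F=\sum f_\alpha\xi^\alpha$ with $w_\alpha,f_\alpha\in K(t)$. By Lemma \ref{symbol}$(ii)$ we may assume that both are non-zero.

A finitely generated subring of $K(t)$ lies in some $R[t,q^{-1}]$, with $R\subset K$ finitely generated and $q\in R[t]$ monic. Every reduction $R\rightarrow\F$ extends to a reduction $R[t,q^{-1}]\rightarrow\F(t)$. So for a suitable $R$ and all its reductions we have, over $\F(t)$,
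$$W^p=\sum f_\alpha^p\,\xi^{p\alpha}.\eqno{(*)}$$

Fix $c$ in an algebraic closure $\overline K$ of $K$. Let $v(W)$, resp. $v(F)$, be the least order at $t=c$ of the $w_\alpha$, resp. of the $f_\alpha$. We claim that $v(W)=v(F)$.

Write each non-zero coefficient of $W$ and $F$ as $(t-c)^ra(t)/b(t)$, with $a,b\in\overline K[t]$ and $a(c)b(c)\neq0$. Adjoin to $R$ the element $c$, the coefficients of all these polynomials and the inverses of the $a(c)b(c)$. Choose a reduction of the resulting ring. Then $(*)$ holds, and the orders at $t=c$ of all the coefficients are unchanged.

The element $u=(t-c)^{-v(W)}\sum w_\alpha\xi^\alpha$ has coefficients regular at $c$, not all vanishing there. The structure constants of $\n'$ are polynomials in $t$, and setting $t=c$ gives the Lie algebra $\n_\F/\F(y-cz)$. Hence the class of $u^p$ has coefficients regular at $c$. By Lemma \ref{symbol}$(i)$, applied to this last Lie algebra, they do not all vanish at $c$. It follows that the least order of a coefficient on the left hand side of $(*)$ is $p\,v(W)$. On the right hand side it is $p\,v(F)$. This proves the claim.

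Now $W\in M$ if and only if $v(W)\geq0$ for all $c\in\overline K$, and similarly for $F$. This gives the first assertion. When the $f_\alpha$ are polynomials one has $f_\alpha(y)^p=s(f_\alpha(y))$. Then $(*)$ is the identity $W^p=s(F)$ in $M_\F$, which gives the second.
\end{proof}

\section{Reduction by Weierstrass sections.}\label{4}

By Lemma \ref{kernel}, the centres $Z(A)$ and $Z(P)$ of any datum lie in the algebras attached to its kernel. Thus the following statement makes sense.

\begin{thm}\label{general}
For every datum there is a $\k$-algebra isomorphism $\Phi:Z(A)\rightarrow Z(P)$ such that each $(W,\Phi(W))$ is a Frobenius pair for $\n$. Moreover $A$ is commutative if and only if $P$ is Poisson commutative.
\end{thm}

By Lemma \ref{symbol}$(ii)$, such a map $\Phi$ is unique and preserves symbols. Hence Theorem \ref{general} implies Theorem \ref{main}. Its proof occupies the rest of this section.

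\subsection{}

The following lemma provides the sections. It will be applied both to $M$ and to $O$.

\begin{lemma}\label{section}
Let $V$ be a vector space in characteristic zero, with endomorphisms $y$ and $D$ such that $Dy-yD=1$ and $D$ is locally nilpotent. Let $\h_0$ be a space of endomorphisms commuting with $y$, with $[D,\h_0]\subset\h_0$. Then the projection $V\rightarrow V/yV$ maps $V^{\h_0}\cap\ker D$ bijectively onto $(V/yV)^{\h_0}$.
\end{lemma}

\begin{proof}
The operator $\pi=\sum_{r\geq0}(-y)^rD^r/r!$ satisfies $D\pi=0$ and $\pi y=0$. It is the identity on $\ker D$, and $(1-\pi)V\subset yV$. Hence $V=\ker D\oplus yV$.

It remains to show that if $v\in\ker D$ and $\h_0v\subset yV$, then $\h_0v=0$. The space $\h_0v$ is stable under $D$, since $D\eta v=[D,\eta]v$. If it were non-zero, it would contain a non-zero element of $\ker D\cap yV$.
\end{proof}

\subsection{}\label{4.2}

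We argue by induction on $\dim_KL$, the field $K$ being allowed to vary.

Suppose first that $\n=Kz$, so that $\h=0$ and $M(\n)=O(\n)=K$. By Lemma \ref{kernel}, both centres equal $\{a\in K\mid\xi(a)=0\text{ for all }\xi\in L\}$. Take $\Phi$ to be the identity; clearly $(a,a)$ is a Frobenius pair. Each of the two commutativity conditions means that $L=Kz$.

Now suppose that $\n\neq Kz$ and set $y=e_1$. If $y\in\h+Kz$, add a multiple of $z$ to it so that $y\in\h$; this preserves \ref{2.1}$(*)$. There is a $K$-linear form $\varphi$ on $L$ with
$$[\xi,y]=\varphi(\xi)z.$$
Set $L_0=\ker\varphi$, $\n_0=\n\cap L_0$ and $\h_0=\h\cap L_0$. Being the centralizer of $y$, the space $L_0$ is a Lie--Rinehart subalgebra. It contains $y$ and $z$, and $Ky$ is an ideal of it.

There are three cases. In each we construct a datum $(K',L',z,\h')$ with $\dim_{K'}L'<\dim_KL$. Objects attached to it carry a prime. In particular $\Phi'$ is given by the induction hypothesis.

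\subsection{The case $y\in\h$.}

Here $[\h,y]\subset\h\cap Kz=0$, so $\h\subset L_0$. Take $K'=K$, $L'=L_0/Ky$ and $\h'=\h/Ky$. By \ref{2.1} this is a datum, and $M'=M(L_0)$, $O'=O(L_0)$.

If $L_0\neq L$, choose $x\in L$ with $\varphi(x)=1$. For $m\in M(L_0)$ one has $yx^rm=-rx^{r-1}m$. By \ref{2.2}$(*)$, every element of $M$ annihilated by $y$ therefore lies in $M(L_0)$. The same argument applies to $O$.

Thus $A=A'$ and $P=P'$, whether or not $L_0=L$. Take $\Phi=\Phi'$. The identity $W^p=s(\Phi(W))$ holds in $M(\n_0)_\F$, hence in $M(\n)_\F$.

\subsection{The case $\varphi(\h)\neq0$.}\label{4.4}

Choose $x\in\h$ with $[x,y]=z$. Then $y\notin\h+Kz$, since otherwise $z\in\h$. Take $K'=K$ and $L'=L_0/Ky$, and let $\h'$ be the image of $\h_0$. This is a datum.

\subsubsection{}

Let $M_0$, $O_0$ be the spaces attached to the datum $(K,L_0,z,\h_0)$. Since $L=Kx\oplus L_0$ and $\h=Kx\oplus\h_0$, the natural maps $M_0\rightarrow M$ and $O_0\rightarrow O$ are bijective. Moreover $M'=M_0/yM_0$ and $O'=O_0/yO_0$.

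Set $D=\ad x$. For $\xi\in L_0$ one has
$$[[x,\xi],y]=[x,[\xi,y]]-[\xi,z]=0.$$
So $D$ preserves $L_0$, and hence also $\n_0$ and $\h_0$. As $x\in\n$, the derivation $D$ is $K$-linear and nilpotent on $L_0$. It induces locally nilpotent operators on $M_0$ and $O_0$. Under the above bijections these give the action of $x$, and $Dy-yD=1$.

By Lemma \ref{section}, setting $y=0$ gives bijections $A\rightarrow A'$ and $P\rightarrow P'$. Geometrically, the hyperplane $y=0$ is a Weierstrass section for the one-parameter group generated by $x$. Products and brackets may be computed on representatives in $U(L_0)$ and $S(L_0)$, where $y$ is central. Hence these bijections are isomorphisms of associative and of Poisson algebras respectively. Define $\Phi$ by transporting $\Phi'$.

\subsubsection{}

Take $W\in Z(A)$ and $F=\Phi(W)$. We must show that $(W,F)$ is a Frobenius pair. By Lemma \ref{kernel}, $W$ lies in $M(\n)=M_0(\n_0)$ and $F$ lies in $O(\n)=O_0(\n_0)$. Consider a reduction, in which we may assume $\F$ infinite, and set
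$$N=M_0(\n_0)_\F,\qquad E=W^p-s(F)\in N.$$
The images of $W$ and $F$ form a Frobenius pair for $\n'=\n_0/Ky$. So $E\in yN$ for almost all reductions.

The automorphism $\exp(aD)$ of $\n_0$ depends polynomially on $a$. It preserves $\h_0$, fixes $z$, $W$ and $F$, and sends $y$ to $y+az$. These are finitely many polynomial identities in $a$, so they hold for almost all reductions and all $a\in\F$. An automorphism fixing $W$ and $F$ also fixes $W^p$ and $s(F)$, hence $E$.

Consequently $E\in(y+a)N$ for every $a\in\F$. Since $N$ is a free $\F[y]$-module and $\F$ is infinite, $E=0$ as required.

\subsection{The case $\varphi(\h)=0$ and $y\notin\h+Kz$.}

Here $y$ is itself an invariant, and we adjoin it to the base field.

\subsubsection{}

Set $K'=K(t)$. Extend the action of $L$ on $K$ to $K'$ by $\xi(t)=\varphi(\xi)$. This is a Lie action, because the Jacobi identity gives
$$\varphi([\xi,\xi'])=\xi(\varphi(\xi'))-\xi'(\varphi(\xi)).$$
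It makes $K'\otimes_KL$ a Lie--Rinehart algebra over $K'$. Its kernel is $K'\otimes\n_0$, since the linear forms $\varphi$ and $\xi\mapsto\xi(a)$, $a\in K$, which define the kernel, take values in $K$ on $L$. The element $y-tz$ lies in this kernel and commutes with $L$. Set
$$L'=(K'\otimes_KL)/K'(y-tz),$$
and let $\h'$ be the image of $K'\otimes\h$. Since $\n_0$ is stable under $L$ and contains $\h$, this is a datum by \ref{2.1}. Its kernel $\n'$ is obtained from $\n_0$ and its central element $y$ by the construction of \ref{3.3}.

Choose a basis of a complement to $\h+Kz$ in $L$ which begins with $y$ and contains a basis of a complement to $\h+Kz$ in $\n_0$. The ordered monomials in the elements other than $y$ form a $K'$-basis of $M'$. The natural map, which sends $y$ to $t$, identifies $M$ with their $K[t]$-span. The same holds for $O\subset O'$.

The action of $\h$ commutes with multiplication by $K'$. Hence $A=A'\cap M$ and $A'=K'A$, and likewise $P=P'\cap O$ and $P'=K'P$. Since $K[t]\subset A$, an element commuting with $A$ commutes with $K'$, and so with $A'$. Therefore
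$$Z(A)=Z(A')\cap M,\qquad\text{and similarly}\qquad Z(P)=Z(P')\cap O.$$
In the same way $A$ is commutative if and only if $A'$ is, and $P$ is Poisson commutative if and only if $P'$ is.

\subsubsection{}

Take $W\in Z(A')$. Then $(W,\Phi'(W))$ is a Frobenius pair for $\n'$. By Proposition \ref{poles}, applied to $\n_0$, one has $W\in M$ if and only if $\Phi'(W)\in O$. Hence $\Phi'$ restricts to an isomorphism $\Phi$ of $Z(A)$ onto $Z(P)$. By the same proposition each $(W,\Phi(W))$ is a Frobenius pair for $\n_0$, and so for $\n$.

This completes the proof of Theorem \ref{general}, hence of Theorem \ref{main} and Corollary \ref{CGcor}. \qed

\section{Eigenvalues.}

\subsection{}\label{5.1}

Return to the situation of \ref{1.2}, with $\k=\mathbb C$. Take $\ell\in\Gamma\cap i\g_{\mathbb R}^*$ and a subalgebra $\b_{\mathbb R}$ with $\ell([\b_{\mathbb R},\b_{\mathbb R}])=0$, for example a polarization at $\ell$. Let $\b$ be its complexification.

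The character of $B=\exp\b_{\mathbb R}$ with differential $\ell$ defines a homogeneous line bundle on $G/B$. The $H$-orbit of the base point is closed and carries an invariant measure. Since $\ell$ extends $\lambda$, this measure defines a generalized section $u_\ell$ of the bundle with $\h_\lambda u_\ell=0$. Up to conventions on complex conjugation, it is the Penney distribution. Note that $Wu_\ell$ is defined for all $W\in A$.

\begin{prop}
If $W\in Z(A)$ and $Wu_\ell=cu_\ell$ with $c\in\mathbb C$, then $c=\Phi(W)(\ell)$.
\end{prop}

\begin{proof}
Join $B$ to $G$ by a chain of connected subgroups, each normal of codimension one in the next. This presents $G/B$ as an iterated bundle of affine lines and gives it polynomial coordinates. At each stage, the $H$-orbit is either the full preimage of the orbit below or the graph of a polynomial over it. Subtracting these polynomials, we obtain coordinates $x=(x',x'')$, centred at the base point, in which the orbit is given by $x''=0$.

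In the usual trivialization $u_\ell=e^{\theta(x')}\delta(x'')$, with $\theta$ a polynomial. Changing the trivialization by $e^\theta$, we may assume $u_\ell=\delta(x'')$. Each $\xi\in\g$ acts by an operator
$$T_\xi=v_\xi+f_\xi,\qquad v_\xi=\sum_jv_{\xi,j}\partial_j,$$
with polynomial coefficients, and $v_\xi$ is locally nilpotent on polynomials.

For $\xi\in\b$ one has $v_\xi(0)=0$ and $f_\xi(0)=\ell(\xi)$. For $\xi\in\h$, invariance of the measures gives $v_\xi\delta(x'')=0$, so $f_\xi(0)=\lambda(\xi)=\ell(\xi)$. Thus the linear form $\xi\mapsto\ell(\xi)-f_\xi(0)$ vanishes on $\b+\h$. Hence there are scalars $\kappa_j$, equal to zero for the indices belonging to $x'$, such that
$$\ell(\xi)=f_\xi(0)+\sum_j\kappa_jv_{\xi,j}(0)\quad\text{for all }\xi\in\g.\eqno{(*)}$$

Let $N$ be the module generated by $u_\ell$ over the Weyl algebra. It is the quotient of that algebra by the left ideal generated by the $\partial'$ and the $x''$, and its basis consists of the monomials in $x'$ and $\partial''$. The relations $\h_\lambda u_\ell=0$ and $Wu_\ell=cu_\ell$ hold in $N_\F$ for almost all reductions. So with $F=\Phi(W)$ we obtain
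$$s(F)u_\ell=W^pu_\ell=c^pu_\ell.$$

In the Weyl algebra over $\F$, a vector field $v=\sum v_j\partial_j$ and a polynomial $f$ satisfy the standard $p$-curvature formula
$$(v+f)^p=\sum_jv_j^p\partial_j^p+f^p+\sum_jv^p(x_j)\partial_j+v^{p-1}(f).$$
Apply it to $T_\xi$, for $\xi$ in a basis of $\g$. For almost all reductions the last two terms vanish, by local nilpotency.

Now take the quotient of $N_\F$ by the central elements $x_j^p$ and $\partial_j^p-\kappa_j^p$. It has as a basis the monomials in $x'$ and $\partial''$ with exponents less than $p$, so the image of $u_\ell$ is non-zero. By $(*)$, the operator $T_\xi^p$ acts on this quotient by $\ell(\xi)^p$. Hence $s(F)$ acts by $F(\ell)^p$. It follows that $c=F(\ell)$ for almost all reductions, and therefore in $\mathbb C$.
\end{proof}

When $\tau$ has finite multiplicities, $\ell$ is generic and $\b_{\mathbb R}$ is a polarization, Fujiwara \cite{Fu2} showed that $u_\ell$ is an eigenvector for all of $A$. By the proposition, the eigenvalue of $W$ is the polynomial $\Phi(W)$. By Theorem \ref{main}, every invariant polynomial arises from exactly one operator.

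\subsection{Comments.}

\begin{rem}
Suppose that $A$ is commutative and that the action of $\h$ on $\Gamma$ admits a Weierstrass section $\ell_0+V$. Then $W\mapsto\Phi(W)|_{\ell_0+V}$ is an isomorphism of $A$ onto $\k[\ell_0+V]$. Thus a linearization of the invariant polynomials also linearizes the invariant differential operators.
\end{rem}

\begin{rem}
In general $\Phi^{-1}$ is not given by symmetrization. Let $\g$ have basis $\eta,a,b,c$, with non-zero brackets $[a,b]=c$, $[\eta,b]=a$ and $[\eta,a]=-c$. Take $\h=\k\eta+\k c$, with $\lambda(\eta)=0$ and $\lambda(c)=1$. Then $P=\k[F]$, where $F=a^2/2+b$. The same expression defines $W\in A$, and $(W,F)$ is a Frobenius pair by Jacobson's formula. So $\Phi(W^3)=F^3$, whereas the symmetrization of $F^3$ in the variables $a,b$ is $W^3-1/4$.
\end{rem}

\begin{rem}
We make no claim about Duflo's conjecture for Lie algebras which are not nilpotent. For a semisimple element $\xi$ with integer eigenvalues, the central element modulo $p$ is $\xi^p-\xi$. The identity $W^p=s(F)$ would then have to be modified, and Proposition \ref{poles} no longer applies as it stands.
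\end{rem}

\end{document}
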